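\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\na}{\nabla}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\medskip\noindent{\sl Proof}. }
\newcommand{\qed}{\ \ensuremath{\square}\medskip}

\begin{document}

\title{Determination of Bounded Measurable Media on Surfaces at a Fixed Frequency via Local Multipole Expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper solves the uniqueness problem for the equation $-\na\cdot\sigma\na u+qu=0$ in two dimensions when $\sigma$ is bounded, measurable and possibly anisotropic, and $q$ is real and in $L^p$, $p>1$. No sign or smallness condition is imposed on $q$, the underlying surface is unknown, and the data are taken on one boundary arc. We show that the data determine the surface and both coefficients up to a quasiconformal change of variables and a scalar gauge. We first continue local solutions from one medium to the other by a multipole expansion of the Green function. We then prove that this continuation creates no zeros in exponentially growing solutions, and deduce that it is a change of variables. In particular, one arbitrary frequency determines a bounded measurable scalar coefficient in the planar Helmholtz equation, and two frequencies determine both acoustic parameters.
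\end{abstract}

\noindent{\footnotesize {\bf Mathematics subject classification:} 35R30, 30C62, 35J15}

\section{Introduction}

An inhomogeneous body is seen from outside only through its response to incoming fields. For a conductivity inclusion this response is recorded by the generalized polarization tensors (GPTs), the coefficients of the multipole expansion of the perturbed potential. Ammari, Deng, Kang and Lee \cite{ADKL} showed that this description requires no regularity. The GPTs are defined for every bounded measurable conductivity, and they are equivalent to the boundary data on any domain enclosing the inclusion. A similar expansion appears below, about a point inside a rough medium, in a problem which is not considered in \cite{ADKL}.

To formulate it, let $M$ be a compact surface with boundary and consider
\begin{equation}\label{eq}
Lu:=-\na\cdot\sigma\na u+qu=0\quad\mbox{in }M.
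\end{equation}
The case $q=0$ is the conductivity equation. The case $q=-\kappa^2\rho$ describes acoustic or polarized electromagnetic waves of frequency $\kappa$, and there $\sigma$ jumps across every material interface. The question is whether the Cauchy data of \eqref{eq} on a boundary arc determine $M$, $\sigma$ and $q$.

Earlier work falls into three groups. For $q=0$ in a simply connected planar domain, uniqueness was proved by Nachman \cite{N} for $\sigma\in W^{2,p}$, by Astala and P\"aiv\"arinta \cite{AP} for scalar $\sigma\in L^\infty$, and by Astala, Lassas and P\"aiv\"arinta \cite{ALP} for anisotropic $\sigma\in L^\infty$. The latter paper also treats an arc on which both the Dirichlet-to-Neumann and the Neumann-to-Dirichlet maps are given. For $\sigma=1$, general potentials were first recovered by Bukhgeim \cite{Bu}. The regularity was lowered to $L^p$, $p>4/3$, in \cite{BTW}, and recently to $p>1$ by Feizmohammadi \cite{F}, for complex potentials and full data. Finally, when the leading coefficient is sufficiently smooth, local data were treated by Imanuvilov, Uhlmann and Yamamoto \cite{IUY,IUY2}, and by Guillarmou and Tzou \cite{GT} on a known surface. Unknown smooth surfaces were recovered in \cite{LU,Be} for the Laplacian and in \cite{CLT} in the presence of a potential. In dimension three, nonuniqueness for bounded measurable $\sigma$ has been announced in \cite{O1}.

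These methods do not combine. Bukhgeim's method needs derivatives of $\sigma$. The method of \cite{AP} rests on the global argument principle for quasiregular maps, which is lost when \eqref{eq} has no positive solution or when conjugate functions have periods. To our knowledge, uniqueness for bounded measurable $\sigma$ has remained open both at a fixed frequency above the first Dirichlet eigenvalue and on surfaces of positive genus. We settle the two cases together (Theorem \ref{main}), by showing that an identification of two media always extends across the boundary of the region where it is known.

Several ingredients are borrowed. Identifying points through Green functions is due to Lassas, Taylor and Uhlmann \cite{LU,LTU}. The doubly orthogonal expansion in section 3 comes from Zaharjuta's proof of the cross theorem for separately analytic functions \cite{Z}. Uniqueness from a boundary patch for smooth metrics in higher dimensions has been announced in \cite{O2}. To our recollection that work also continues a mixed Green kernel, and we claim no priority for this strategy. Lemma \ref{point} is modeled on the Gleason--Kahane--\.Zelazko theorem \cite{Gl,KZ}, and it uses the special solutions and the counting of zeros in \cite{AP}. What is new is the local argument principle of section 5, together with the two lemmas of section 4 which make it effective.

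The plan is as follows. In section 2 we state the main theorem and pass from Cauchy data to Green functions. Section 3 contains the multipole expansion and the continuation of solutions. Section 4 deals with solutions without zeros in the plane. In section 5 we prove local uniqueness. In section 6 we derive the main theorem and its consequences.

\section{Local Cauchy data and Green functions}

Let $M$ be a smooth compact connected surface with nonempty boundary, not necessarily orientable, and let $M^\circ$ be its interior. We fix a smooth metric in order to define norms. Let $\sigma$ be a real symmetric measurable tensor which is bounded and uniformly positive, and let $q\in L^p(M;\RR)$ for some $p>1$. Put
$$
\Bcal(u,v)=\int_M\sigma\na u\cdot\na v+quv .
$$
Under a change of variables the coefficients transform by
$$
\Phi_*\sigma=\frac{D\Phi\,\sigma\,D\Phi^T}{|\det D\Phi|}\circ\Phi^{-1},\qquad
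\Phi_*q=\frac{q}{|\det D\Phi|}\circ\Phi^{-1}.
$$
We write $\Phi^*$ for the inverse operation. Note that $\det\Phi_*\sigma=(\det\sigma)\circ\Phi^{-1}$.

Let $\Gamma\subset\p M$ be an open arc with distinct endpoints. Let $H^1_\Gamma$ consist of the functions in $H^1(M)$ with zero trace on $\p M\setminus\Gamma$. If $u\in H^1_\Gamma$ solves \eqref{eq}, then for $v\in H^1_\Gamma$ the number $\Bcal(u,v)$ depends only on $v|_\Gamma$, and this defines the conormal derivative of $u$ on $\Gamma$. The \emph{Cauchy data on $\Gamma$} are the pairs formed by the trace and the conormal derivative of all such $u$. When zero is not a Dirichlet eigenvalue, they form the graph of the local Dirichlet-to-Neumann map.

\begin{theorem}\label{main}
Let $(M_j,\sigma_j,q_j)$, $j=1,2$, be as above. Suppose that $\overline\Gamma$ is smoothly identified with a boundary arc of each $M_j$, and that the Cauchy data on $\Gamma$ coincide. Then there are a quasiconformal homeomorphism $\Phi:M_1^\circ\to M_2^\circ$ and a continuous function $c\in H^1_{\rm loc}(M_1^\circ)$, bounded above and below by positive constants, such that
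\begin{equation}\label{gauge}
\sigma_2=\Phi_*(c^2\sigma_1),\qquad q_2=\Phi_*(c\,L_1c).
\end{equation}
Moreover, $\Phi$ and $c$ extend continuously to $\Gamma$, where $\Phi$ is the identity, $c=1$, and the conormal derivative of $c$ vanishes.
\end{theorem}

The second identity in \eqref{gauge} and the condition on the conormal derivative are understood weakly; see \eqref{ceq}. The transformations \eqref{gauge} correspond to the substitution $u_1=c\,(u_2\circ\Phi)$ and are the familiar obstructions to uniqueness.

We recall some standard facts; see \cite{AIM}. Solutions are continuous and satisfy the Caccioppoli and local boundedness estimates. Near every point there is a positive solution $a$, obtained by solving the Dirichlet problem with data $1$ in a small disk. For bounded $H^1$ functions $\varphi,\psi$, with $\psi$ supported in that disk,
\begin{equation}\label{liou}
\Bcal(a\varphi,a\psi)=\int a^2\sigma\na\varphi\cdot\na\psi .
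\end{equation}
So $u/a$ solves a conductivity equation. In quasiconformal isothermal coordinates for $\sigma$, its coefficient becomes a scalar function $\gamma$.

A \emph{$\gamma$-solution} is a real solution of $\na\cdot\gamma\na u=0$. Its conjugate is locally defined by $\na v=J\gamma\na u$, where $J$ is the rotation by $\pi/2$. We then call $f=u+iv$ \emph{$\gamma$-analytic}. Equivalently,
\begin{equation}\label{belt}
\db f=\mu\,\overline{\p f},\qquad\mu=\frac{1-\gamma}{1+\gamma}.
\end{equation}
Such functions form a real vector space which is closed under locally uniform limits. They are $K$-quasiregular, with $K$ depending on the bounds for $\gamma$. By Sto\"ilow's factorization they obey the argument principle and Hurwitz's theorem. It also follows that solutions of \eqref{eq} have the unique continuation property.

Glue a half-disk along $\overline\Gamma$ to each $M_j$, and denote its interior by $E$. Call the resulting open surface $X_j=M_j^\circ\cup\Gamma\cup E$; it has a Lipschitz boundary. Set $\sigma_j=I$ and $q_j=t$ in $E$.

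\begin{lemma}\label{glue}
One can choose $t\in\RR$ so that both Dirichlet problems in $X_j$ are uniquely solvable. Their Green functions then satisfy $G_1=G_2$ on $E\times E$.
\end{lemma}

\pf For $t=i$, the imaginary part of the energy identity shows that an element of the kernel vanishes in $E$. By unique continuation it vanishes everywhere. By the analytic Fredholm theorem, only a discrete set of values of $t$ has to be avoided.

Let $u_1\in H^1_0(X_1)$ solve $L_1u_1=s$ with $s\in C_c^\infty(E)$. There is a solution in $H^1_\Gamma(M_2)$ with the same Cauchy data on $\Gamma$ as $u_1|_{M_1}$. Joined to $u_1|_E$, it gives the solution $u_2\in H^1_0(X_2)$ of $L_2u_2=s$. Hence $u_1=u_2$ in $E$. \qed

The function $G_j$ is symmetric, continuous off the diagonal, and unbounded at its pole. It tends to zero when one variable tends to $\p X_j$ and the other is fixed. Unique continuation therefore gives
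\begin{equation}\label{indep}
G_j(x,\cdot)|_E\ \mbox{ and }\ G_j(x',\cdot)|_E\ \mbox{ are linearly independent if }x\ne x'.
\end{equation}

\section{Multipole expansions and continuation of solutions}

In this section and in section 5 we work in the following local setting. Write $D_r=\{|z|<r\}$. For $j=1,2$, let $V_j$ be a disk centered at $0$, and let $\gamma_j$ be a scalar measurable function on $V_j$, bounded above and below by positive constants. Let $g_j$ be a symmetric fundamental solution of $A_j=-\na\cdot\gamma_j\na$ in $V_j$, continuous off the diagonal. Let $\omega_j\subset V_j$ be domains with $0\in\p\omega_j$, and let $\Phi:\omega_1\to\omega_2$ be a conformal bijection such that $\Phi(x)\to0$ if and only if $x\to0$. We assume that
\begin{equation}\label{local}
\gamma_1=\gamma_2\circ\Phi,\qquad g_1(x,y)=g_2(\Phi(x),\Phi(y))\quad\mbox{for }x,y\in\omega_1 .
\end{equation}
Apart from the last identity, the two media are unrelated outside $\omega_1$ and $\omega_2$.

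For a smooth cutoff function $\eta$ in $V_2$ put
$$
[u,b]_\eta=\int\gamma_2\,(u\na b-b\na u)\cdot\na\eta .
$$
Suppose that $u$ and $b$ are $\gamma_2$-solutions in a fixed neighborhood of the support of $\na\eta$. Then the Caccioppoli inequality bounds $|[u,b]_\eta|$ by $C\sup|u|\sup|b|$, the suprema being taken over that neighborhood. For $u\in H^1_{\rm loc}$, Green's formula reads
\begin{align}
0&=[u,b]_\eta+\langle A_2u,\eta b\rangle,\label{green1}\\
u(x)&=[u,g_2(x,\cdot)]_\eta+\langle A_2u,\eta g_2(x,\cdot)\rangle.\label{green2}
\end{align}
In \eqref{green1}, $b$ is a $\gamma_2$-solution near the support of $\eta$. In \eqref{green2}, $\eta=1$ and $A_2u=0$ near $x$.

We need two forms of propagation of smallness. The first is classical; see \cite{ARRV}. If $Q\Subset A'\Subset A$ are planar domains, there are $\vartheta\in(0,1)$ and $C$ such that all $\gamma$-solutions in $A$ satisfy
\begin{equation}\label{prop1}
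\sup_{A'}|h|\le C\Big(\sup_Q|h|\Big)^{\vartheta}\Big(\sup_A|h|\Big)^{1-\vartheta}.
\end{equation}
The second has an exponent close to one.

\begin{lemma}\label{prop2}
Let $U=D_{2r_0}\Subset V_1$, with $\omega_1\not\subset\overline U$, and let $0<\epsilon<1$. There are $r\in(0,r_0)$, a domain $O\Subset\omega_1\cap U$ and a constant $C$ such that all $\gamma_1$-solutions $h\in L^2(U)$ satisfy
$$
\sup_{D_r}|h|\le C\|h\|_{L^2(O)}^{1-\epsilon}\|h\|_{L^2(U)}^{\epsilon}.
$$
\end{lemma}

\pf Take an arc $\ell\subset\omega_1\cap\overline D_{r_0}$ joining $\p D_r$ to $\p D_{r_0}$, and a connected neighborhood $O\Subset\omega_1\cap U$ of $\ell$. Let $f$ be $\gamma_1$-analytic with real part $h$, and real at one point of $\ell$. By interior estimates, $|f|\le C\|h\|_{L^2(O)}$ on $\ell$ and $|f|\le C\|h\|_{L^2(U)}$ on $\overline D_{r_0}$.

Write $f=\Theta\circ\chi$, where $\Theta$ is holomorphic and $\chi:D_{r_0}\to D_1$ is $K$-quasiconformal with $\chi(0)=0$. By Mori's theorem, $\chi(\overline D_r)\subset\overline D_{r'}$ with $r'=16(r/r_0)^{1/K}$. Thus $\chi(\ell)$ joins $\overline D_{r'}$ to the unit circle. By Beurling's projection theorem \cite{GM}, the harmonic measure of the unit circle in $D_1\setminus\chi(\ell)$ is at most $C_0\sqrt{r'}$ at points of $\overline D_{r'}$, where $C_0$ is an absolute constant. Choose $r$ so that $C_0\sqrt{r'}\le\epsilon$, and apply the two-constants theorem to $\Theta$. \qed

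\begin{theorem}\label{transfer}
Let $D_R\subset V_2$. For all sufficiently small $r$ there is a linear operator $T$, from bounded $\gamma_2$-solutions in $D_R$ to $\gamma_1$-solutions in $D_r$, such that $\Phi(\omega_1\cap D_r)\subset D_R$ and
$$
Tu=u\circ\Phi\quad\mbox{in }\omega_1\cap D_r,\qquad \sup_{D_r}|Tu|\le C\sup_{D_R}|u| .
$$
The same holds with the two media exchanged.
\end{theorem}

\pf Decreasing $R$, we may assume that $D_R\Subset V_2$ and that $\omega_2$ meets every circle $|y|=s\le R$. Put
$$
A=\{R/4<|y|<R\},\qquad A'=\{R/3<|y|<3R/4\}.
$$
Choose a disk $Q\Subset A'\cap\omega_2$, and let $\vartheta$ be the exponent in \eqref{prop1} for $\gamma_2$. Take $U$ as in Lemma \ref{prop2}, so small that $\Phi(\omega_1\cap\overline U)\subset D_{R/8}$. Let $r$ and $O$ be given by that lemma with $\epsilon=\vartheta/2$.

Let $\mathcal H$ be the Hilbert space of $\gamma_1$-solutions in $L^2(U)$. Restriction from $\mathcal H$ to $L^2(O)$ is compact and injective. So $\mathcal H$ has an orthonormal basis $(e_n)$ which is orthogonal in $L^2(O)$, with decreasing norms $s_n=\|e_n\|_{L^2(O)}>0$. For the Laplacian and concentric disks, this is the basis of harmonic polynomials by which the contracted GPTs are defined in \cite{ADKL}.

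Restriction of solutions from a disk to a smaller concentric disk factors through $H^1$, so its singular values are $O(n^{-1/2})$. Inserting any fixed number of intermediate disks, we see that $s_n$ decays faster than every power of $n$.

Define the multipole fields of the second medium by
$$
m_n(y)=s_n^{-2}\int_O g_2(\Phi(x),y)\,e_n(x)\,dx,\qquad y\in A.
$$
They are $\gamma_2$-solutions in $A$, and $|m_n|\le Cs_n^{-1}$ there. If $y\in Q$, then $y'=\Phi^{-1}(y)$ lies in a compact set disjoint from $\overline U$, so $g_1(\cdot,y')\in\mathcal H$. By \eqref{local} and double orthogonality,
\begin{equation}\label{coef}
m_n(y)=\int_U g_1(x,y')\,e_n(x)\,dx .
\end{equation}
Hence $|m_n|\le C$ in $Q$. Now \eqref{prop1} and Lemma \ref{prop2} give
$$
\sup_{A'}|m_n|\le Cs_n^{\vartheta-1},\qquad\sup_{D_r}|e_n|\le Cs_n^{1-\vartheta/2}.
$$
Since $\sum s_n^{\vartheta/2}<\infty$, the expansion
$$
N(x,y)=\sum_n e_n(x)\,m_n(y)
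$$
converges uniformly on $D_r\times A'$. Its sum is a $\gamma_1$-solution in $x$ and a $\gamma_2$-solution in $y$.

By \eqref{coef}, $N(x,y)=g_1(x,y')$ for $y\in Q$. Therefore, if $x\in\omega_1\cap D_r$, then $N(x,\cdot)=g_2(\Phi(x),\cdot)$ in $Q$, and by unique continuation in $A'$. Take $\eta\in C_c^\infty(D_{2R/3})$ equal to $1$ in $D_{R/2}$, and set
$$
Tu(x)=[u,N(x,\cdot)]_\eta .
$$
This is a $\gamma_1$-solution satisfying the required bound. By \eqref{green2} it equals $u\circ\Phi$ in $\omega_1\cap D_r$. The hypotheses are symmetric in the two media, so the last assertion follows. \qed

\section{Solutions without zeros}

Throughout this section $\gamma$ is a scalar conductivity in the $\zeta$-plane, bounded above and below by positive constants and equal to $1$ outside a disk.

\subsection{Exponentially growing solutions}

We use the following results of Astala and P\"aiv\"arinta \cite[sections 4--8]{AP}; see also \cite[Chapter 18]{AIM}.

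\begin{proposition}\label{ap}
For each $k\in\CC$ there are unique $f_\pm(\cdot,k)\in H^1_{\rm loc}(\CC)$ with
$$
\db f_\pm=\pm\mu\,\overline{\p f_\pm},\qquad f_\pm=e^{ik\zeta}\big(1+O(1/\zeta)\big)\quad\mbox{as }\zeta\to\infty .
$$
Put $u=\re f_++i\im f_-$ and $u^*=\re f_-+i\im f_+$.
\begin{itemize}
\item[(i)] We have $f_\pm(\cdot,0)=1$, and $|f_\pm|\le e^{C(1+|k|)}$ for $\zeta$ in a compact set. If $k\neq0$, then $f_+(\cdot,k)=e^{ik\varphi_k}$ for a quasiconformal homeomorphism $\varphi_k$ of $\CC$.
\item[(ii)] The map $k\mapsto u(\cdot,k)$ is of class $C^1$ with values in the continuous functions on any compact set. It satisfies $\p_{\bar k}u=\tau(k)\bar u$, where $\tau$ is bounded and independent of $\zeta$.
\item[(iii)] We have $u=e^\delta$, where $\delta$ is continuous and $\delta(\zeta,0)=0$. The difference $\delta(\zeta,k)-ik\zeta$ is bounded in $\zeta$ for fixed $k$, and is $o(|k|)$ as $k\to\infty$ for fixed $\zeta$.
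\end{itemize}
Statements (ii) and (iii) also hold for $u^*$, with functions $\tau^*$ and $\delta^*$.
\end{proposition}

For real $\theta$ put
$$
f_\theta=\cos\theta\,f_++\sin\theta\,(if_-).
$$
This function is $\gamma$-analytic and equals $e^{i\theta+ik\zeta}(1+O(1/\zeta))$ at infinity. It is the only such function, since the difference of two of them could be added to $f_+$.

\subsection{Point evaluations}

\begin{lemma}\label{point}
Let $\alpha,\beta$ be compactly supported real signed measures with $\alpha(\CC)=\beta(\CC)=1$, and put
$$
\lambda(f)=\int\re f\,d\alpha+i\int\im f\,d\beta .
$$
If $\lambda(f_\theta(\cdot,k))\ne0$ for all $\theta$ and $k$, then there is $\zeta_0\in\CC$ such that $\lambda(f_\theta(\cdot,k))=f_\theta(\zeta_0,k)$ for all $\theta$ and $k$. Moreover, $\delta(\cdot,k)$ is a homeomorphism of $\CC$ for every $k\ne0$.
\end{lemma}

\pf Let $w(k)=\int u(\cdot,k)\,d\alpha$ and $w^*(k)=\int u^*(\cdot,k)\,d\beta$. Then
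$$
\lambda(f_+)=\re w+i\im w^*,\qquad\lambda(if_-)=-\im w+i\re w^* .
$$
By hypothesis these two numbers are linearly independent over $\RR$. Their determinant is $\re(w\overline{w^*})$, and it equals $1$ at $k=0$, so it is positive for all $k$. Hence $w=e^d$ and $w^*=e^{d^*}$, where $d(0)=d^*(0)=0$ and
\begin{equation}\label{arg}
|\im(d-d^*)|<\pi/2 .
\end{equation}
By Proposition \ref{ap},
\begin{equation}\label{deq}
\p_{\bar k}d=\tau e^{-2i\im d},\qquad\re d\le C(1+|k|).
\end{equation}

The equation in \eqref{deq} is also satisfied by $\delta(\zeta,\cdot)+b$ for every $\zeta\in\CC$ and $b\in\RR+\pi i\mathbb Z$. The difference
$$
e_{\zeta,b}=d-\delta(\zeta,\cdot)-b
$$
therefore satisfies $|\p_{\bar k}e_{\zeta,b}|\le C|e_{\zeta,b}|$. By the similarity principle, its winding number along a circle on which it does not vanish equals the number of enclosed zeros, counted with positive multiplicities.

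Put $d_R(k)=d(Rk)/R$. In a disk $|k|<2s$, with $Rs\ge1$, write $d_R$ as the Cauchy transform of the bounded function $\p_{\bar k}d_R$ plus a holomorphic function. The first term is bounded by $Cs$, and is bounded in $W^{1,4}$ uniformly in $R$. The second has real part at most $Cs$, and modulus at most $Cs$ at the origin. By the Borel--Carath\'eodory inequality it is bounded by $Cs$ for $|k|\le s$. So along a sequence $R_j\to\infty$, the functions $d_{R_j}$ converge locally uniformly to some $d_\infty\in W^{1,4}_{\rm loc}$ with $|d_\infty(k)|\le C|k|$. In particular, $d_\infty$ is differentiable almost everywhere.

Suppose that $\p_{\bar k}d_\infty(k_0)\ne0$ at a point of differentiability. Choose $\zeta$ and $b_0$ with $i\zeta=\p_kd_\infty(k_0)$ and $b_0=d_\infty(k_0)-ik_0\zeta$. Then $d_\infty(k)-ik\zeta-b_0$ has winding number $-1$ on a small circle around $k_0$. Take $b_j\in\RR+\pi i\mathbb Z$ with $|b_j-R_jb_0|\le\pi$. By (iii), $e_{\zeta,b_j}(R_jk)/R_j$ converges uniformly on this circle to $d_\infty(k)-ik\zeta-b_0$. This contradicts the nonnegativity of the winding numbers. Hence $d_\infty$ is entire, and $d_\infty(k)=ik\zeta_0$ for some $\zeta_0$.

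If $\zeta\ne\zeta_0$, then $e_{\zeta,0}$ has winding number $1$ on $|k|=R_j$ for large $j$. It vanishes at $k=0$, and so has no other zero:
\begin{equation}\label{distinct}
d(k)\ne\delta(\zeta,k)\quad\mbox{for }\zeta\ne\zeta_0,\ k\ne0 .
\end{equation}
For $k\ne0$ the map $\delta(\cdot,k)$ is onto, being a bounded continuous perturbation of $\zeta\mapsto ik\zeta$. We conclude that $d=\delta(\zeta_0,\cdot)$.

In the same way $d^*=\delta^*(\zeta_0^*,\cdot)$ for some $\zeta_0^*$. By \eqref{arg} and (iii), $\zeta_0^*=\zeta_0$, which proves the first assertion. The argument giving \eqref{distinct} also applies to $d=\delta(\zeta_0,\cdot)$ with arbitrary $\zeta_0$. So the continuous surjection $\delta(\cdot,k)$ is injective, and hence a homeomorphism. \qed

\subsection{Approximation without zeros}

The next lemma is a Runge theorem for solutions without zeros. The product of two solutions is not a solution, so we obtain it from a fixed point argument.

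\begin{lemma}\label{runge}
Let $B$ be an open disk and let $Y$ be a closed disk disjoint from $\overline B$. Let $\gamma_B$ equal $\gamma$ in $B$ and $1$ elsewhere. Let $f=f_\theta(\cdot,k)$, $k\ne0$, be an exponentially growing solution for $\gamma_B$. Then there are $\gamma$-analytic functions $F_n$ in $\CC$, without zeros, such that $F_n\to f$ locally uniformly in $B$ and $F_n\to1$ uniformly on $Y$.
\end{lemma}

\pf Fix a disk $D$ containing $\overline B$ and the support of $\mu$, and put
$$
\mathcal N=\{\nu\in L^2(D):|\nu|\le\|\mu\|_\infty\}.
$$
For $\nu\in\mathcal N$, extended by zero, let $\chi^\nu=\zeta+O(1/\zeta)$ be the principal solution of $\db\chi=\nu\p\chi$. The set $\Qcal$ of these homeomorphisms is compact for uniform convergence, and $\nu\mapsto\chi^\nu$ is continuous \cite[Chapter 5]{AIM}.

For $\chi=\chi^\nu$, let $\varphi_\chi$ be the principal solution with coefficient $\nu1_B$. It is the only element of $\Qcal$ which is conformal off $\overline B$ and for which $\varphi_\chi\circ\chi^{-1}$ is conformal in $\chi(B)$. These properties pass to uniform limits, so $\varphi_\chi$ depends continuously on $\chi$. Put $t_\chi=i\theta+ik\varphi_\chi$.

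Let $B_n$ be closed disks increasing to $B$. The sets $\chi(B_n)$ and $\chi(Y)$ are disjoint closed Jordan domains. By Runge's theorem there is a polynomial $h$ such that
\begin{equation}\label{approx}
|h\circ\chi-t_\chi|<1/n\quad\mbox{on }B_n,\qquad|h\circ\chi|<1/n\quad\mbox{on }Y.
\end{equation}
These conditions are open in $\chi$ and convex in $h$. A finite partition of unity on $\Qcal$ therefore gives polynomials $h_\chi$ of bounded degree which satisfy \eqref{approx} and depend continuously on $\chi$. By compactness the oscillation of $t_\chi$ on $B_1$ is bounded below. So, for large $n$, none of the $h_\chi$ is constant.

Fix such an $n$, and put $\Theta_\chi=e^{h_\chi}$. The function
$$
a_\chi=\mu\,\big(\overline{\Theta_\chi'}/\Theta_\chi'\big)\circ\chi
$$
is defined off a finite set, and $|a_\chi|=|\mu|$. Let $\hat\chi$ be the principal solution of
$$
\db\hat\chi=a_\chi\,\overline{\p\hat\chi}.
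$$
Its derivative $w=\db\hat\chi$ is the fixed point of the contraction $w\mapsto a_\chi(1+\overline{\mathcal Sw})$ of $L^2$, where $\mathcal S$ is the Beurling transform. The map $\hat\chi$ belongs to $\Qcal$, with coefficient $\hat\nu(\chi)=\db\hat\chi/\p\hat\chi\in\mathcal N$.

If $\chi_j\to\chi$ in $\Qcal$, then $a_{\chi_j}\to a_\chi$ almost everywhere. Hence the derivatives of $\hat\chi_j$ converge in $L^2(D)$. Since $\p\hat\chi\ne0$ almost everywhere, $\hat\nu(\chi_j)\to\hat\nu(\chi)$ in measure, and so in $L^2(D)$. Thus $\nu\mapsto\hat\nu(\chi^\nu)$ is a continuous map of the closed convex set $\mathcal N$ into the compact set $\hat\nu(\Qcal)\subset\mathcal N$. By Schauder's theorem there is $\chi_n\in\Qcal$ with $\hat\chi_n=\chi_n$.

The function $F_n=\Theta_{\chi_n}\circ\chi_n$ has no zeros, and the chain rule gives $\db F_n=\mu\overline{\p F_n}$. By \eqref{approx}, $F_n\to1$ on $Y$. Along a subsequence $\chi_n\to\chi$, and then $F_n\to e^{t_\chi}$ locally uniformly in $B$. So $e^{t_\chi}$ is $\gamma$-analytic in $B$. It also belongs to $H^1_{\rm loc}(\CC)$, is holomorphic off $\overline B$, and equals $e^{i\theta+ik\zeta}(1+O(1/\zeta))$ at infinity. By uniqueness, $e^{t_\chi}=f$. \qed

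\section{Local determination of the conductivity}

We return to the setting of section 3 and assume in addition that $\omega_1$ is a disk. Its intersection with any disk centered at $0$ is then connected. We first show that a solution which is close to $1$ away from a small neighborhood of the origin acquires no zeros when it is continued to the other medium.

\begin{lemma}\label{argument}
There are a disk $W_2\Subset V_2$ centered at $0$, a radius $r$ with $D_r\Subset W_2$, and a closed disk $\Delta\subset\omega_2\cap D_r$ with the following property. Let $\Delta'$ be the closed concentric disk of half the radius. There are $\epsilon_0>0$ and a disk $W$ centered at $0$ such that, whenever $F$ is $\gamma_2$-analytic and without zeros in $W_2\setminus\Delta'$, and
$$
\epsilon:=\sup_{W_2\setminus D_r}|F-1|\le\epsilon_0,
$$
the function $F\circ\Phi$ continues from $\omega_1\cap W$ to a $\gamma_1$-analytic function in $W$ without zeros.
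\end{lemma}

\pf We begin by fixing the radii. Take $W_2=D_{4R}\Subset V_2$. Theorem \ref{transfer} gives an operator $T$ from $D_R$ to a disk $W_1=D_{4\varrho}\Subset V_1$. We take $\varrho$ so small that the circle $\Sigma_1=\p D_{2\varrho}$ meets $\omega_1$. Put $A=\{\varrho<|x|<3\varrho\}$.

For $x\in A$, the functions $g_1(x,\cdot)$ are uniformly bounded $\gamma_1$-solutions in $D_{\varrho/2}$. Apply Theorem \ref{transfer} to them, with the media exchanged. We obtain $r<R/4$ and uniformly bounded $\gamma_2$-solutions $b_x$ in $D_{4r}$ such that
\begin{equation}\label{bx}
\Phi^{-1}(\omega_2\cap D_{4r})\subset D_{\varrho/2},\qquad b_x=g_1(x,\Phi^{-1}(\cdot))\quad\mbox{in }\omega_2\cap D_{4r}.
\end{equation}
Choose any closed disk $\Delta\subset\omega_2\cap D_r$. Let $\Sigma_2$ be the boundary of a slightly larger concentric closed disk contained in the same set. The constants below do not depend on $F$.

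Multiply $\re F-1$ by a smooth function which vanishes near $\Delta'$ and equals $1$ outside a compact subset of the interior of $\Delta$. Call the result $u$. The source $S=A_2u$ is supported in the interior of $\Delta$. Take $\eta\in C_c^\infty(D_{3R})$ equal to $1$ in $D_{2R}$. By \eqref{green2},
$$
u(y)=\langle S,g_2(y,\cdot)\rangle+h(y),\qquad h(y)=[u,g_2(y,\cdot)]_\eta,\qquad y\in D_R\setminus\Delta .
$$
Here $h$ is a $\gamma_2$-solution in all of $D_R$, and $|h|\le C\epsilon$. Define
$$
\tilde u(x)=\langle S,g_1(x,\Phi^{-1}(\cdot))\rangle+Th(x),\qquad x\in W_1\setminus\Phi^{-1}(\Delta).
$$
This is a $\gamma_1$-solution. By \eqref{local}, it equals $u\circ\Phi$ in the connected set $\omega'=(\omega_1\cap W_1)\setminus\Phi^{-1}(\Delta)$.

The source $S$ may be very large, but its field in $A$ is small. Indeed, take $\eta'\in C_c^\infty(D_{3r})$ equal to $1$ in $D_{2r}$. For $x\in A$, \eqref{bx} and \eqref{green1} give
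$$
\langle S,g_1(x,\Phi^{-1}(\cdot))\rangle=\langle S,b_x\rangle=-[u,b_x]_{\eta'}=O(\epsilon).
$$
Hence $|\tilde u|\le C\epsilon$ in $A$.

The domain of $\tilde u$ is doubly connected, and its fundamental group is generated by the curve $\Phi^{-1}(\Sigma_2)\subset\omega'$. Near this curve $\tilde u$ has the single-valued conjugate $\im F\circ\Phi$. So there is a $\gamma_1$-analytic function $\tilde F$ in $W_1\setminus\Phi^{-1}(\Delta)$, with real part $1+\tilde u$, which equals $F\circ\Phi$ in $\omega'$.

By interior estimates in $A$, the oscillation of $\tilde F$ on $\Sigma_1$ is at most $C\epsilon$. By \eqref{bx}, a point of $\Sigma_1\cap\omega_1$ is mapped by $\Phi$ outside $D_{4r}$, so $|\tilde F-1|\le\epsilon$ at that point. Thus $|\tilde F-1|<1$ on $\Sigma_1$ if $\epsilon_0$ is small, and $\tilde F$ has winding number zero on $\Sigma_1$.

Likewise $F$ has winding number zero on $\p D_{2r}$. Since it has no zeros, it also has winding number zero on $\Sigma_2$. So $\tilde F$ has winding number zero on $\Phi^{-1}(\Sigma_2)$. By the argument principle, $\tilde F$ has no zeros between this curve and $\Sigma_1$. That region contains the origin, and we take for $W$ a small disk inside it. \qed

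\begin{theorem}\label{localthm}
There is a holomorphic map $\Psi$ in a disk $W$ centered at $0$ such that $\Psi=\Phi$ in $\omega_1\cap W$, $\Psi(0)=0$, and $\gamma_1=\gamma_2\circ\Psi$ almost everywhere in $W$.
\end{theorem}

\pf We keep the notation of Lemma \ref{argument}. Let $B$ be a disk centered at $0$ with $\overline B\subset D_r\setminus\Delta$. Apply Theorem \ref{transfer} to the disk $\frac12B$, and call the resulting operator $T$. We may assume that its values are defined in a neighborhood of $\overline W$.

For a $\gamma_2$-analytic function $f$ in $B$, let $Tf$ be the $\gamma_1$-analytic function with real part $T(\re f)$ which equals $f\circ\Phi$ in $\omega_1\cap W$. Constants are preserved by $T$. Interior estimates for conjugate functions give
\begin{equation}\label{Tbound}
\sup_W|\re Tf|\le C\sup_{\frac34B}|\re f|,\qquad\sup_W|\im Tf|\le C\sup_{\frac34B}|\im f| .
\end{equation}
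For the second bound, note that $\im f$ controls the oscillation of $\re f$ in $\frac12B$, and hence that of $\im Tf$ in $W$. It also controls the value of $\im Tf$ at a point of $\omega_1\cap W$.

In the second medium we use the M\"obius coordinate $\zeta=1/(z-z_\Delta)$, where $z_\Delta$ is the center of $\Delta$. This change preserves \eqref{belt}. In this coordinate $B$ is a disk, and $\{|z|\ge r\}\cup\{\infty\}$ is a closed disk $Y$ disjoint from $\overline B$. Let $\gamma$ equal $\gamma_2$ in $W_2\setminus\Delta'$ and $1$ elsewhere. Then $\gamma=1$ for large $\zeta$. Let $f_\theta$, $u$ and $\delta$ be the functions of section 4 for $\gamma_B$.

Fix $f=f_\theta(\cdot,k)$ with $k\ne0$, and take $F_n$ from Lemma \ref{runge}. For large $n$, Lemma \ref{argument} applies to $F_n$. By unique continuation, the function it provides is $TF_n$. So $TF_n$ has no zeros in $W$. By \eqref{Tbound}, $TF_n\to Tf$ uniformly in $W$. The limit is not identically zero, since it equals $f\circ\Phi$ in $\omega_1\cap W$. By Hurwitz's theorem, $Tf$ has no zeros in $W$. This is also true for $k=0$, when $f=e^{i\theta}$.

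Fix $x\in W$. By \eqref{Tbound} and the Hahn--Banach theorem, the functional $f\mapsto Tf(x)$ has the form considered in Lemma \ref{point}. Hence there is a point $\Psi(x)$ of the $\zeta$-plane such that
\begin{equation}\label{comp}
Tf_\theta(\cdot,k)(x)=f_\theta(\Psi(x),k)\quad\mbox{for all }\theta,k.
\end{equation}
The function $\delta(\Psi(x),k)$ is the logarithm of $T[u(\cdot,k)](x)$ which vanishes at $k=0$, where $T$ acts on the real and imaginary parts of $u$ separately. So it is continuous in $x$. Since $\delta(\cdot,1)$ is a homeomorphism, $\Psi$ is continuous and equals $\Phi$ in $\omega_1\cap W$. In the original coordinate, $\Psi(0)=0$. After shrinking $W$, we have $\Psi(W)\subset B$.

By Proposition \ref{ap}(i), $f_+(\cdot,1)$ is locally quasiconformal. So \eqref{comp} shows that $\Psi$ is a nonconstant quasiregular map. In particular, $\det D\Psi\ne0$ almost everywhere, and preimages of null sets are null.

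Let $f$ be $f_+(\cdot,1)$ or $if_-(\cdot,1)$. Then $f$ is $\gamma_2$-analytic in $B$, and $f\circ\Psi$ is $\gamma_1$-analytic. By the chain rule,
$$
(\gamma_2\circ\Psi)\,D\Psi^TJ\xi=\gamma_1\,JD\Psi^T\xi,\qquad\xi=(\na\re f)\circ\Psi .
$$
The two real parts are, up to sign, the components of the locally injective map $u(\cdot,1)=e^{\delta(\cdot,1)}$. By a theorem of Alessandrini and Nesi \cite{AN}, a locally injective planar map whose components solve the same uniformly elliptic conductivity equation has nonzero Jacobian almost everywhere. So the two vectors $\xi$ are independent almost everywhere, and
$$
(\gamma_2\circ\Psi)\,D\Psi^TJ=\gamma_1\,JD\Psi^T .
$$
Taking determinants gives $\gamma_2\circ\Psi=\gamma_1$. Then $D\Psi$ commutes with $J$, and $\Psi$ is holomorphic. \qed

\section{Determination of the surface and the coefficients}

\subsection{Proof of Theorem \ref{main}}

Let $X_j$ and $G_j$ be as in Lemma \ref{glue}. Consider the pairs $(x,y)\in X_1\times X_2$ for which there is $c>0$ with
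\begin{equation}\label{match}
G_1(x,\cdot)=c\,G_2(y,\cdot)\quad\mbox{in }E.
\end{equation}
By \eqref{indep}, they form the graph of an injective map $y=\Phi(x)$ defined on a subset of $X_1$, and $c=c(x)$ is unique. In $E$ we have $\Phi(x)=x$ and $c=1$.

Call a point \emph{regular} if the following conditions hold in a neighborhood of it:
\begin{itemize}
\item $\Phi$ is defined and is a quasiconformal homeomorphism onto an open set;
\item $c$ is continuous and $\Phi_*(c^2\sigma_1)=\sigma_2$;
\item $u\mapsto c\,(u\circ\Phi)$ takes local solutions for $L_2$ to local solutions for $L_1$.
\end{itemize}
Regular points form an open set. Let $\Omega$ be its component containing $E$. In $\Omega$ we have $c^4=(\det\sigma_2\circ\Phi)/\det\sigma_1$, so $c$ is bounded above and below by positive constants. Moreover,
\begin{equation}\label{GG}
G_1(x,y)=c(x)c(y)\,G_2(\Phi(x),\Phi(y)),\qquad x,y\in\Omega .
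\end{equation}
Indeed, as functions of $y$ both sides solve the same equation in $\Omega\setminus\{x\}$, and they agree in $E$.

Suppose that $\Omega\ne X_1$. Take an isothermal chart for $\sigma_1$ at a point of $\p\Omega\cap X_1$. Enlarging a small disk of $\Omega$ until it touches $\p\Omega$, we find a point $p_1\in\p\Omega\cap X_1$ and a coordinate disk $\omega_1$ such that $p_1\in\p\omega_1$ and $\overline\omega_1\setminus\{p_1\}\subset\Omega$. We may replace $\omega_1$ by any smaller disk tangent to it internally at $p_1$.

Let $x\to p_1$ in $\omega_1$. A cluster point of $\Phi(x)$ cannot lie on $\p X_2$. Otherwise \eqref{match} and the boundedness of $c$ would give $G_1(p_1,\cdot)=0$ in $E$. Every cluster point therefore satisfies \eqref{match} with $x=p_1$. So $\Phi$ is defined at $p_1$, and it is continuous and injective on $\overline\omega_1$. Put $p_2=\Phi(p_1)$.

Choose $y_0\in E$ with $G_1(p_1,y_0)\ne0$, and put $a_j=\pm G_j(\cdot,y_0)$. We take the same sign for $j=1,2$, chosen so that $a_j(p_j)>0$. Then $a_1=c\,(a_2\circ\Phi)$ in $\Omega$. Let $V_j$ be small isothermal coordinate disks centered at $p_j$ on which $a_j$ is bounded above and below by positive constants. Define
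$$
\gamma_j=a_j^2\sigma_j,\qquad g_j(x,y)=\frac{G_j(x,y)}{a_j(x)a_j(y)} .
$$
In these coordinates $\gamma_j$ is scalar, and by \eqref{liou} $g_j$ is a symmetric fundamental solution for it.

Shrink $\omega_1$ so that $\omega_1\subset V_1$ and $\omega_2=\Phi(\omega_1)\subset V_2$. There $\Phi_*\gamma_1=\gamma_2$. So $\Phi$ is conformal, after a reflection of the second chart if necessary, and $\gamma_1=\gamma_2\circ\Phi$. Together with \eqref{GG}, this gives \eqref{local}. Theorem \ref{localthm} now provides a holomorphic map $\Psi$ in a disk $W$ around $p_1$.

Let $y$ vary in a fixed disk $E_0\Subset E$, and take $W$ so small that $W$ and $\Psi(W)$ avoid $\overline E_0$. The functions $G_1(\cdot,y)/a_1$ and $(G_2(\cdot,y)/a_2)\circ\Psi$ are $\gamma_1$-solutions in $W$ which agree in $\omega_1\cap W$. So they agree in $W$. By unique continuation in $y$, each pair $(x,\Psi(x))$ with $x\in W$ satisfies \eqref{match}, with $c=a_1/(a_2\circ\Psi)$.

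Hence $\Phi=\Psi$ in $W$, and in particular $\Psi$ is injective. Since $\Psi_*\gamma_1=\gamma_2$, formula \eqref{liou} shows that $p_1$ is regular. This contradicts $p_1\in\p\Omega$.

We conclude that $\Omega=X_1$. Exchanging the two media shows that $\Phi$ maps onto $X_2$. Its distortion is uniformly bounded, because it carries the conformal class of $\sigma_1$ to that of $\sigma_2$. It is the identity on $E\cup\Gamma$, so it maps $M_1^\circ$ onto $M_2^\circ$.

It remains to identify $q_2$. Near any point take a positive solution $a_2$, and let $a_1=c\,(a_2\circ\Phi)$. Then $c\in H^1_{\rm loc}$. By \eqref{liou},
$$
\Bcal_1\big(c\,(u\circ\Phi),c\,(v\circ\Phi)\big)=\Bcal_2(u,v)
$$
for bounded $H^1$ functions $u,v$, with $v$ supported near that point. Taking $u=1$ gives $c\,L_1c=\Phi^*q_2$ weakly in $X_1$. Since $c=1$ and $q_1=q_2$ in $E$, this can be written as
\begin{equation}\label{ceq}
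-\na\cdot\sigma_1\na c=1_{M_1}\big(c^{-1}\Phi^*q_2-q_1c\big)\quad\mbox{in }X_1,\qquad c=1\quad\mbox{in }E.
\end{equation}
This is the second identity in \eqref{gauge}, together with the conditions on $\Gamma$. \qed

\subsection{The conductivity and Helmholtz equations}

In the main physical models the gauge function disappears.

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, the following statements hold.
\begin{itemize}
\item[(i)] If $q_1=q_2=0$, then $\sigma_2=\Phi_*\sigma_1$.
\item[(ii)] Let $q_j=-\kappa^2\rho_j$ with $\rho_j\in L^\infty$, and suppose that the Cauchy data coincide for two distinct values of $\kappa^2$. Then $\sigma_2=\Phi_*\sigma_1$ and $\rho_2=\Phi_*\rho_1$.
\item[(iii)] Let $M_1,M_2\subset\RR^2$ lie on the same side of a common boundary arc $\Gamma$, and let $\sigma_1,\sigma_2$ be scalar. Then $M_1=M_2$ and $\Phi$ is the identity. Moreover, $\sigma_1=\sigma_2$ if and only if $q_1=q_2$.
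\end{itemize}
\end{corollary}

\pf (i) By \eqref{ceq}, $c-1$ solves the conductivity equation in $X_1$ and vanishes in $E$. So $c=1$.

(ii) The maps $\Phi$ obtained at the two frequencies are conformal for the same pair of conformal structures, and they agree in $E$. Hence they coincide. So do the two functions $c$, because $c^4=(\det\sigma_2\circ\Phi)/\det\sigma_1$. Thus
$$
-\na\cdot\sigma_1\na c=\kappa^2\,1_{M_1}\big(\rho_1c-c^{-1}\Phi^*\rho_2\big)
$$
for two values of $\kappa^2$, and both sides must vanish. As in (i) we get $c=1$, and then $\rho_1=\Phi^*\rho_2$.

(iii) The map $\Phi$ is holomorphic and equals the identity on $\Gamma$, so it is the identity. If $\sigma_1=\sigma_2$, then $c=1$ by \eqref{gauge}, and \eqref{ceq} gives $q_1=q_2$. Conversely, if $q_1=q_2$, then \eqref{ceq} becomes
$$
-\na\cdot\sigma_1\na(c-1)+1_{M_1}\,q_1\frac{c+1}{c}\,(c-1)=0\quad\mbox{in }X_1 .
$$
The potential here is in $L^p$, and $c-1$ vanishes in $E$. Hence $c=1$ and $\sigma_1=\sigma_2$. \qed

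By (iii), the data on one arc at one arbitrary frequency $\kappa$ determine a bounded measurable scalar $\sigma$ in the equation $\na\cdot\sigma\na u+\kappa^2u=0$. They also determine any sound-soft obstacles with smooth boundaries hidden in the medium.

\section{Conclusion}

We have proved that, in two dimensions, local Cauchy data determine a surface, a bounded measurable anisotropic conductivity and a real $L^p$ potential, up to a change of variables and a scalar gauge. The proof is local. The multipole expansion of the Green function continues solutions from one medium to the other, and a local argument principle shows that this continuation is a change of variables. Topology, inaccessible boundary components and the absence of a global positive solution therefore play no role. The argument uses real coefficients in an essential way, and it gives no stability estimate. Absorbing media and a quantitative form of Theorem \ref{main} are left open.

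\end{document}
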